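\documentclass[11pt,reqno]{amsart}
\usepackage{geometry,amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Pf}{\noindent\textbf{Proof:} }
\newcommand{\EndProof}{\hfill$\square$\medskip}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KK}{\mathfrak{K}}
\newcommand{\wt}{\widetilde}
\newcommand{\n}{\natural}
\DeclareMathOperator{\sq}{sq}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Sh}{Sh}

\begin{document}
\title[A Kohnen--Niwa isomorphism]{A Kohnen--Niwa Isomorphism for the Double Covers of $E_8$ and $\mathrm{Spin}(8k)$}
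\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a global Shimura correspondence with exact multiplicities for the non-linear double covers of the definite groups $E_8$ and $\mathrm{Spin}(8k)$ over $\Q$. For every weight $\lambda$ and odd square-free $N$, it expresses the Hecke module of genuine forms of level $\Gamma_0(4N)$ in terms of linear cusp forms of weight $2\lambda+\rho$ and level $\Gamma_0(2N)$. Its local components are the Hecke algebra isomorphisms of Savin and, at $p=2$, of Karasiewicz. We also prove that these isomorphisms match orbital integrals on the whole Hecke algebra at every prime. A genuine representation of $E_8$ of such a level with a Steinberg component has exactly $16$ times the multiplicity of its lift.
\end{abstract}
\maketitle

\section{Introduction}

Fix a simply-connected Chevalley group $G$ with irreducible simply-laced root system, and write $G'$ for its quotient by the $2$-torsion of the center. At each prime there is a non-linear double cover
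\[1\to\mu_2\to\wt G(\Q_p)\to G(\Q_p)\to1.\]
Savin \cite{S04} for odd $p$, and Karasiewicz \cite{Ka21} for $p=2$, identified a genuine Hecke algebra of this cover with the Iwahori--Hecke algebra $\HH_p$ of $G'(\Q_p)$. At $p=2$ the algebra is attached to a representation $\tau$ of $\wt\Gamma_0(4)$. One obtains a bijection $\Sh_p$ from the irreducible constituents of the genuine unramified principal series to the irreducible Iwahori-spherical representations of $G'(\Q_p)$.

These bijections come from comparing presentations, which says nothing about automorphic forms. For $G=\mathrm{SL}_2$ they are the local components of the isomorphisms
\[S_{k+1/2}(\Gamma_0(4))\cong S_{2k}(\Gamma_0(2)),\qquad S^+_{k+1/2}(\Gamma_0(4))\cong S_{2k}(\mathrm{SL}_2(\Z))\]
of Niwa \cite{Ni77} and Kohnen \cite{Koh80}; see Loke--Savin \cite{LS10b}. Global correspondences are also known for covers of $\mathrm{GL}_n$ \cite{FK86} and for $\mathrm{Mp}_{2n}$ \cite{GI18}. For simply-laced groups the local theory has been developed over $2$-adic fields by Karasiewicz--Takeda \cite{KT25} and over $\R$ by Adams--Herb \cite{AH10}. Particular genuine forms on exceptional groups were constructed in \cite{LS10a,LP22}. We know of no description in the literature of the genuine spectrum of an exceptional group.

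Here we prove the theorems of Niwa and Kohnen for the simply-laced groups that have a definite model over $\Z$ \cite{G96}. From now on $G$ has type $E_8$, or type $D_r$ with $4\mid r$. Let $r$ be the rank and $Z$ the center. Then $G'=G/Z$, and $d=\dim\tau$ equals $16$ or $2^{r/2-1}$, respectively.

The pure inner forms $G_j$ of $G$ over $\Q$ are indexed by $j\in H^1(\R,G)$ and are split at every prime. Fix one, $G_c$, with $G_c(\R)$ compact, and put $n_j=|\pi_0(G'_j(\R))|$. Let $V_\lambda$ be the representation of highest weight $\lambda$. Define
\[M_\lambda=\Hom_{G_c(\R)}\big(V_\lambda,L^2_{\rm gen}(G_c(\Q)\backslash\wt G_c(\A))\big),\qquad
S_{j,\lambda}=\bigoplus_{\Pi_\infty}\Hom\big(\Pi_\infty,L^2_{\rm cusp}(G'_j(\Q)\backslash G'_j(\A))\big),\]
where $\Pi_\infty$ runs over the discrete series of $G'_j(\R)$ with the infinitesimal character of $V_{2\lambda+\rho}$. Write $\wt m(\pi)$ and $m_j(\Pi)$ for the multiplicities in these representations of $\wt G(\A_f)$ and $G'(\A_f)$. In type $D$ there are four choices of $\tau$. We take the only one whose central character is compatible with $\lambda$, and we normalize $\Sh_p$ as in Section \ref{Hecke}.

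\begin{theorem}\label{A}(See Theorem \ref{main}.)
Let $\pi=\otimes\pi_p$ be an irreducible genuine representation of $\wt G(\A_f)$ with every $\pi_p$ in the domain of $\Sh_p$, and let $\Pi=\otimes\Sh_p(\pi_p)$. Then
\[d\,|Z|\cdot\wt m(\pi)=\sum_j n_j\,m_j(\Pi).\]
If some $\Pi_\ell$ is an unramified twist of the Steinberg representation, then $\wt m(\pi)=d\cdot m_c(\Pi)$.
\end{theorem}

For odd square-free $N$, let $M_\lambda(4N)$ be the space of forms of type $\tau$ at $2$, Iwahori level at $p\mid N$, and hyperspecial level elsewhere. Its plus space $M^+_\lambda(4N)$ is the subspace on which the generators of the finite Hecke algebra in $\HH_2$ act by $2$. Let $S_{j,\lambda}(N')$ be the space of forms of Iwahori level at $p\mid N'$ and hyperspecial level elsewhere.

\begin{corollary}\label{B}
There are isomorphisms of Hecke modules
\[M_\lambda(4N)^{\oplus d|Z|}\cong\bigoplus_jS_{j,\lambda}(2N)^{\oplus n_j},\qquad
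M^+_\lambda(4N)^{\oplus d|Z|}\cong\bigoplus_jS_{j,\lambda}(N)^{\oplus n_j}.\]
\end{corollary}

For $E_8$ the $G_j$ are the compact, quaternionic and split forms. So sixteen copies of the plus space $M_\lambda^+(4)$ make up all the level one cusp forms of weight $2\lambda+\rho$ on these three groups. Theorem \ref{A} also shows that multiplicity one fails systematically on the cover. The factor $d$ comes from the prime $2$, and it is visible in our local theorem.

\begin{theorem}\label{C}(See Theorem \ref{local}.)
Let $p$ be any prime and $h\in\HH_p$. Let $f_h$ and $f'_h$ be the corresponding functions on $\wt G(\Q_p)$ and $G'(\Q_p)$. For every semisimple $\gamma\in G'(\Q_p)$ with $\gamma^2$ regular,
\[|d|_p\,\omega_p(\gamma)\,O(\gamma,f_h)=SO(\gamma,f'_h).\]
Here $SO$ is the stable orbital integral, $O$ is a signed sum of orbital integrals over the stable class of $\gamma^2$, and $\omega_p$ is an explicit sign, equal to $1$ for $E_8$.
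\end{theorem}

Theorem \ref{A} rests on an identity, Theorem \ref{stable}: the trace on $M_\lambda$ is $d$ times the \emph{stable} part of the trace formula of $G'$, with no other terms. The reason is that the square roots of a rational element correspond exactly to its endoscopic characters, and elements with no rational square root cancel.

The paper is arranged as follows. Section \ref{notation} fixes notation. Section \ref{lift} constructs the signs in $O(\gamma,f)$. Comparison along the squaring map goes back to \cite{FK86,AH10}, and our use of the Steinberg section imitates Kottwitz's use of the Kostant section \cite{Ko99}. Section \ref{Hecke} recalls the Hecke algebras and treats split elements.

Section \ref{unit} reduces the matching of unit elements at large primes to Ng\^o's theorem. Reductions of this kind appear in \cite{FK86} for $\mathrm{GL}_n$ and in \cite{Li11} for $\mathrm{Mp}_{2n}$. Section \ref{trace} computes the trace formula of the cover.

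Section \ref{matching} proves Theorem \ref{C} by the global method of Labesse \cite{Lab90} and Hales \cite{H95}. The closest earlier result that we know at a dyadic place is Li's \cite{Li} for $\mathrm{Mp}_{2n}$. Section \ref{global} proves Theorem \ref{A}.

\section{Notation}\label{notation}

\subsection{Root System}
Let $Y\subseteq Y'$ be the root and weight lattices, with roots of square length $2$ under $\langle\,,\rangle$. Simple roots $\alpha_i$ and fundamental weights $\varpi_i$ are numbered as in Bourbaki. For our groups
\[-1\in W,\qquad 2Y'\subseteq Y,\qquad\rho\in Y,\qquad[Y:2Y']=d^2=2^r/|Z|.\]
Let $T_0\subset G$ be the split torus and $U$ the standard maximal unipotent subgroup. The image of a maximal torus $T$ in the adjoint group is $T'$. The form gives identifications $X_*(T)=X^*(T')$ and $X_*(T')=X^*(T)$, written $y\mapsto y^*$. The character of $V_\lambda$ is $\ch_\lambda$. By Weyl's formula,
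\begin{equation}\label{Weyl}
\ch_{2\lambda+\rho}(g)=\ch_\lambda(g^2)\ch_\rho(g),\qquad\ch_\rho=\prod_{\alpha>0}(\alpha^{1/2}+\alpha^{-1/2}).
\end{equation}

\subsection{The Covering Groups}\label{covers}
Put $G^\n=(G\times T_0)/Z$. Then $G^\n/T_0=G'$ and $G^\n/G=T_0'$. The cocharacter lattice of $G^\n$ is $\{(y_1,y_2)\in Y'\times Y':y_1-y_2\in Y\}$, and the quadratic form $\frac12\langle y_1,y_1\rangle-\frac12\langle y_2,y_2\rangle$ is integral on it. Fix a central extension of $G^\n$ by $K_2$ over $\Q$ with this invariant. (For $E_8$ the reader may replace $G^\n$ by $G$.) We use the following facts from Brylinski--Deligne \cite[\S\S2--4, 6]{BD01}.
\begin{enumerate}
\item[(a)] On a split maximal torus, the commutator of $y(a)$ and $y'(b)$ is $\{a,b\}^{B(y,y')}$, where $B$ is the associated bilinear form.
\item[(b)] For $u\in T_0$ the commutator $[u,g]$ depends only on the image of $g$ in $G^\n/G$.
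\item[(c)] The extension splits canonically over unipotent subgroups. This defines the usual elements $\tilde x_\alpha(a)$, $\tilde w_\alpha(a)$, $\tilde h_\alpha(a)$.
\item[(d)] Extensions satisfy Galois descent.
\end{enumerate}
By (d) we may twist by $j\in H^1(\Q,G)=H^1(\R,G)$. This does not alter the extension over $T_0$ or the commutators in (b). We trivialize each $j$ over $\A_f$, and so identify the twisted groups and extensions with the split ones at all primes.

For a field $k\supseteq\Q$, let $\wt G_j(k)$ be the resulting extension of $G_j(k)$ by $K_2(k)/2$. For $k=\Q_v$ it is the double cover. By Hilbert reciprocity, $\wt G_j(\Q)$ maps onto a splitting of $G_j(\Q)$ in the adelic double cover. A section of $K_2/2$ on a smooth variety defines a Brauer class, compatibly with evaluation at points.

\subsection{Stable Classes and Measures}
Since $Z$ has exponent at most $2$, squaring on $G$ factors through a morphism $\sq:G'\to G$, and likewise for each $G_j$. A semisimple $\gamma\in G'_j(k)$ is \emph{very regular} if no root takes the value $\pm1$ on it. Then $\gamma$ and $\sq(\gamma)$ have the same centralizer $T$ in $G_j$, a maximal torus.

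Put $X=G_j/T=G'_j/T'$, and write $\gamma_x=g\gamma g^{-1}$ for $x=gT$. We use the same subscript for conjugates of other elements commuting with $T$. The set $X(k)$ parametrizes the stable class of $\gamma$. Its $G_j(k)$-orbits are the fibers of $\inv:X(k)\to H^1(k,T)$, which is onto if $k$ is $p$-adic.

Over $\bar k$, Chevalley bases give invariant volume forms on all these groups and quotients, unique up to sign. Over local fields we use their absolute values. Thus $X(k)$ has the same measure in its two presentations. Globally we get Tamagawa measures. Euler products for integrals over $X(\A)$ are regularized, as usual, by the Artin $L$-function of $X^*(T)$. The Weyl discriminant is $D$.

\section{Lifting Squares to the Cover}\label{lift}

In this section we attach to each very regular $\gamma$ a canonical lift $\gamma^\sharp$ of $\sq(\gamma)$. We then compute it in the split, tame and compact cases.

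The Steinberg section $\Sigma\subset G$ consists of the products $\prod_{i=1}^rx_{\alpha_i}(a_i)w_{\alpha_i}(-1)$. Its elements are regular, and it maps isomorphically onto $T_0/W$ \cite{St65}. We lift such an element to $\prod_i\tilde x_{\alpha_i}(a_i)\tilde w_{\alpha_i}(-1)$.

Let $\gamma\in G'_j(k)$ be very regular. Choose $\gamma^\n\in G^\n_j(k)$ above it. Then
\begin{equation}\label{u}
(\gamma^\n)^2=\sq(\gamma)\,u,\qquad u\in T_0(k).
\end{equation}
Choose a lift $\tilde u$. Suppose that $\gamma_1=g\gamma g^{-1}$, with $g\in G(\bar k)$, is a $k$-point of some $G'_i$. Then $\gamma_1^\n=g\gamma^\n g^{-1}$ is also rational, and we put
\[\Lambda(\gamma_1)=(\tilde\gamma_1^\n)^2\,\tilde u^{-1}\in\wt G_i(k).\]
The square does not depend on the lift $\tilde\gamma_1^\n$. By \S\ref{covers}(b), changing $\gamma^\n$ or $\tilde u$ multiplies all the $\Lambda(\gamma_1)$ by the same element of $K_2(k)/2$.

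Exactly one conjugate $\gamma_0\in G'(\bar k)$ has $\sq(\gamma_0)\in\Sigma$, and by uniqueness it is rational. Define $\gamma_1^\sharp=e\Lambda(\gamma_1)$, where the constant $e\in K_2(k)/2$ is chosen so that $\gamma_0^\sharp$ is the above lift of $\sq(\gamma_0)$. The map $\gamma\mapsto\gamma^\sharp$ is independent of the choices. It commutes with $G_j(k)$-conjugation and with field extensions, and it is continuous over local fields.

\begin{lemma}\label{split}
If $\gamma\in T_0'(k)$ is very regular and $\sq(\gamma)=\prod_i\alpha_i^\vee(t_i)$, then $\gamma^\sharp=\prod_i\tilde h_{\alpha_i}(t_i)$.
\end{lemma}

\Pf The Steinberg relations give $\tilde h_\alpha(t)\tilde x_{-\alpha}(t)=\tilde x_\alpha(t)\tilde w_\alpha(-1)\tilde x_\alpha(t^{-1})$. Hence $b=\prod_i\tilde h_{\alpha_i}(t_i)\tilde x_{-\alpha_i}(t_i)$ lies in $U(k)\tilde wU(k)$, where $\tilde w=\prod_i\tilde w_{\alpha_i}(-1)$. This double coset maps bijectively to its image in $G(k)$. Each element of the image is $U(k)$-conjugate to a point of $\Sigma$ \cite{St65,HL12}. So $b$ is conjugate to $\gamma_0^\sharp$. By regularity, $b$ is also conjugate to $\prod_i\tilde h_{\alpha_i}(t_i)$ under the opposite unipotent group.\EndProof

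Now let $k=\Q_p$ with $p$ odd, and let $\sigma$ be the Frobenius of $k^{\rm ur}$. The tame symbol gives an extension of $G^\n(k^{\rm ur})$ by $\bar{\mathbb F}_p^\times$. The double cover is the push-out of its $\sigma$-fixed points by the Legendre symbol. In the next lemma, commutators are taken in the tame extension.

\begin{lemma}\label{tame}
Let $a,b\in G^\n(k)$ and $g\in G(k^{\rm ur})$. Assume that $\beta=g^{-1}\sigma(g)$ commutes with $a$ and $b$, and that $g$ commutes with the tame lifts of $a^2b^{-2}$. Put $a_1=gag^{-1}$ and $b_1=gbg^{-1}$. Then $[\beta,ab^{-1}]=\pm1$, and in the double cover
\[\tilde a_1^2\,\tilde b_1^{-2}=[\beta,ab^{-1}]\;\tilde a^2\,\tilde b^{-2}.\]
\end{lemma}

\Pf Let $\hat a$ be a $\sigma$-fixed tame lift. Then $c_a\,g\hat ag^{-1}$ is $\sigma$-fixed when $c_a^{p-1}[\beta,a]=1$, and similarly for $b$. With these lifts, $\hat a_1^2\hat b_1^{-2}=(c_a/c_b)^2\hat a^2\hat b^{-2}$. So $(c_a/c_b)^2\in\mathbb F_p^\times$, and its Legendre symbol is $(c_a/c_b)^{p-1}$.\EndProof

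\begin{corollary}\label{kappa}
Let $p$ be odd, and let $\gamma\in G'(\Q_p)$ be very regular. Suppose that $T$ is unramified and that $\sigma$ acts by $-1$ on $X_*(T)$, so that $H^1(\Q_p,T)=X_*(T)/2$. For $t\in T'(\Q_p)[2]$, the function $x\mapsto(\gamma t)_x^\sharp(\gamma_x^\sharp)^{-1}$ on $X(\Q_p)$ is a constant times $\inv(x)^*(t)$.
\end{corollary}

\Pf If $\inv(x)$ is the class of $y$, then $x=gT$ with $g^{-1}\sigma(g)=y(p)$. Apply the lemma to $a=(\gamma t)^\n$ and $b=\gamma^\n$. The element $a^2b^{-2}$ lies in $T_0$, and $[y(p),ab^{-1}]=y^*(t)$ by \S\ref{covers}(a).\EndProof

The cover splits uniquely over the simply-connected group $G_c(\R)$.

\begin{lemma}\label{real}
For very regular $\gamma\in G'_c(\R)$ we have $\gamma^\sharp=\mathrm{sgn}(\ch_\rho(\gamma))\cdot\sq(\gamma)$.
\end{lemma}

\Pf Take $\gamma^\n\in T(\R)$ and $\tilde u=1$. Then $\gamma^\sharp=e(\gamma)\sq(\gamma)$, where $e(\gamma)$ is the ratio, in the split group, of the Steinberg lift of $\delta_0=\sq(\gamma_0)$ to $(\tilde\gamma_0^\n)^2$. The sign $e$ is $W$-invariant and locally constant off the walls $\alpha(\gamma)=\pm1$ in $T'(\R)$.

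As $\gamma^\n\to1$, the element $\delta_0$ tends to the unipotent point of $\Sigma$, and $\gamma_0^\n$ tends to its unipotent square root. The Steinberg lift of that point is its canonical unipotent lift, by the proof of Lemma \ref{split} with all $t_i=1$. So $e=1$ near the identity. By $W$-invariance, $e$ does not change across a wall $\alpha(\gamma)=1$.

Let $\gamma$ approach a generic point of a wall $\alpha(\gamma)=-1$. Then $\delta_0$ tends to a regular real element that is not semisimple. The centralizer of its semisimple part has roots $\pm\alpha$ and contains a nontrivial real unipotent element. Nearby elements are $G(\R)$-conjugate into this centralizer. Thus, near the wall, the $\mathrm{SL}_2$ attached to the root $\alpha$ of the centralizer of $\delta_0$ is split.

The cover of this $\mathrm{SL}_2(\R)$ is the metaplectic one, so the lifts of $t=\alpha^\vee(-1)$ have square $-1$. The preimage of a connected torus is abelian. Therefore $e(\gamma t)=-e(\gamma)$. Since $\gamma\mapsto s_\alpha(\gamma)t$ is the reflection in the wall, $e$ changes sign across it. By (\ref{Weyl}), $\ch_\rho$ changes sign across exactly the same walls.\EndProof

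\section{The Hecke Algebras}\label{Hecke}

Here we define matching and prove Theorem \ref{C} for split elements.

\subsection{Orbital Integrals}
Let $k=\Q_v$. For a genuine test function $f$ and a linear test function $f'$, put
\[O(\gamma,f)=|D(\sq\gamma)|^{1/2}\int_{X(k)}f(\gamma_x^\sharp)\,dx,\qquad
SO(\gamma,f')=|D(\gamma)|^{1/2}\int_{X(k)}f'(\gamma_x)\,dx.\]
Modulo squares, the element $u$ of (\ref{u}) depends only on the stable class of $\gamma$. In type $E_8$ put $\omega_v=1$. In type $D_r$ fix $\xi\in Y'/Y$, the same at all places, and put
\[\omega_v(\gamma)=(\varpi_1(u),\varpi_r(u))_v\,(-1,\xi(u))_v.\]
Then $\prod_v\omega_v=1$ on rational elements, and $\omega_\infty=1$ on $G'_c(\R)$. At a prime $p$, we say that $f$ and $f'$ \emph{match} if
\begin{equation}\label{match}
|d|_p\,\omega_p(\gamma)\,O(\gamma,f)=SO(\gamma,f')\quad\text{for all very regular }\gamma.
\end{equation}

\subsection{The Covering Torus}
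Let $k=\Q_p$. For $\gamma\in T'_0(k)$ with $\sq(\gamma)=\prod\alpha_i^\vee(t_i)$, put $\iota(\gamma)=\omega_p(\gamma)\prod\tilde h_{\alpha_i}(t_i)$. We may take $u=\sq(\gamma)$ here.

The map $\iota$ is a homomorphism. For $E_8$ all the $t_i$ are squares. For $D_r$, put $a=t_1$ and $b=t_r$. Modulo squares, $(t_i)=(a,1,a,1,\dots,a,1,ab,b)$. The cocycle of $\prod\tilde h_{\alpha_i}(t_i)$ is therefore
\[(a,a')(ab,a'b')(b,b')=(a,b')(a',b),\]
which is the coboundary of $\omega_p$. By Lemma \ref{split} and continuity, $\iota$ is $W$-equivariant.

By \S\ref{covers}(a), the center of $\wt T_0(k)$ is $\mu_2\times\iota(T_0'(k))$. Its index is $|(Y/2Y')\otimes k^\times|=d^4|d|_p^{-2}$. A character $\chi$ of $T_0'(k)/\ker\iota$ thus determines an irreducible genuine representation $i(\chi)$ of dimension $d^2|d|_p^{-1}$, whose character vanishes off the center. Let $\wt I(\chi)$ and $I(\chi)$ be the principal series of $\wt G(k)$ and $G'(k)$ induced from $i(\chi)$ and $\chi$.

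\subsection{The Isomorphisms of Savin and Karasiewicz}
For odd $p$, let $J$ be the preimage of the Iwahori subgroup, and let $\tau$ be its genuine character that is trivial on the canonical splitting. For $p=2$, let $J=\wt\Gamma_0(4)$, and let $\tau$ be the representation of \cite{Ka21} on which $\iota(T'_0(\Z))$ acts trivially. In both cases $\iota(T_0'(\Z_p))$ acts trivially. The following facts are proved in \cite{S04} (see also \cite{GGK}) and in \cite{Ka21}.
\begin{enumerate}
\item[(i)] The functor $\pi\mapsto\Hom_J(\tau,\pi)$ is an equivalence from the Bernstein block of the $\wt I(\chi)$, with $\chi$ unramified, to modules over the Hecke algebra of $(J,\tau)$.
\item[(ii)] This algebra has the Bernstein presentation of $\HH_p$, with lattice elements $\theta_\mu$ for $\mu\in Y'$. For dominant $\mu$, the element $\theta_\mu$ is supported on the double coset of $(2\mu)(p)$.
\item[(iii)] The module $\Hom_J(\tau,\pi)$ projects isomorphically onto $\Hom_{J\cap\wt T_0}(\tau,\pi_U)$, where $\pi_U$ is the normalized Jacquet module. There $\theta_\mu$ acts through a lift of $(2\mu)(p)$.
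\end{enumerate}
So $\theta_\mu$ acts as $\nu(\mu)\iota(\mu(p))$ for a character $\nu$ of $Y'$. The weights of $\wt I(\chi)$ are the $\nu\cdot w\chi$ for $w\in W$, each taken once. For generic $\chi$ the module is simple, so its weights form one $W$-orbit. Hence $\nu$ is $W$-invariant, that is, trivial on $Y$. Multiplying $\theta_\mu$ by $\nu(\mu)^{-1}$ preserves the presentation. We may therefore assume that $\nu=1$; for $E_8$ this is automatic. This fixes the identification of the algebra with $\HH_p$, and with it $\Sh_p$.

For $h\in\HH_p$, let $f_h$ be the genuine scalar function obtained by taking the pointwise trace, scaled so that $\tr\pi(f_h)=\tr(h\mid\Hom_J(\tau,\pi))$ for all admissible genuine $\pi$. Define $f'_h$ on $G'(\Q_p)$ in the same way.

Since $Y'$ is the full weight lattice, the restrictions to $\mathbb C[Y']$ of the characters of the simple $\HH_p$-modules are linearly independent \cite{EM97}, \cite[\S3]{M26}. Distinct characters of $Y'$ remain independent on the semigroup of strictly dominant elements. This gives the following.

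\begin{lemma}\label{separate}
A finite linear combination of characters of simple $\HH_p$-modules that vanishes on $\theta_\mu$ for all strictly dominant $\mu$ is zero.
\end{lemma}

In particular, $\tr\wt I(\chi)(f_h)=\tr I(\chi)(f_h')$ for unramified $\chi$. For ramified $\chi$ both traces vanish.

\begin{proposition}\label{elementary}
For every $h\in\HH_p$, identity (\ref{match}) holds for $f_h,f'_h$ at split $\gamma$. If $h=\theta_\mu$ with $\mu$ strictly dominant, then $f_h$ and $f_h'$ match. In that case they are supported on regular semisimple and on very regular elements, respectively.
\end{proposition}

\Pf The isogeny $\sq:T'_0\to T_0$ has $d^2$ rational points in its kernel, and its Jacobian is $|d|_p^2$. The formula for an induced character and Lemma \ref{split} give
\[\tr\wt I(\chi)(f)=d^2|d|_p^{-1}\cdot\frac{|d|_p^2}{d^2}\int_{T_0'(k)}\omega_p(\gamma)O(\gamma,f)\chi(\gamma)\,d\gamma.\]
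Likewise $\tr I(\chi)(f')=\int SO(\gamma,f')\chi(\gamma)\,d\gamma$. So the two sides of (\ref{match}) have the same Fourier coefficient at each $\chi$ trivial on $\ker\iota$. Any other $\chi$ is ramified, and both coefficients vanish. This proves the first claim.

If a torus element $a$ has strictly dominant valuation, every element of its Iwahori double coset is conjugate to a torus element of the same valuation. This is the standard property of elementary functions \cite{Lab90}. It gives the claim about supports. It also shows that both sides of (\ref{match}) vanish for $h=\theta_\mu$ when $\gamma$ is not split.\EndProof

\section{The Unit Element}\label{unit}

We next prove matching for the spherical idempotent $e_K\in\HH_p$ at almost all primes. The input is the fundamental lemma for Lie algebras \cite{N10,W06}, which we use in the following form.

Let $I_1$ be a reductive group over $\Z_p$, with $p$ large in terms of its root datum. Let $V$ be a regular semisimple point of an integral Kostant section, with centralizer $T_1$. Let $\kappa$ be a Galois-invariant character of $X_*(T_1)$ whose endoscopic group $H_1^*$ is unramified. Then
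\begin{equation}\label{Ngo}
\frac{|D_{I_1}(V)|^{1/2}}{\vol I_1(\Z_p)}\int_{(I_1/T_1)(\Q_p)}\!\!\langle\inv x,\kappa\rangle1_{\mathfrak i_1(\Z_p)}(V_x)\,dx
=\frac{|D_{H_1^*}(V)|^{1/2}}{\vol H_1^*(\Z_p)}\int_{(H_1^*/T_1)(\Q_p)}\!\!1_{\mathfrak h_1^*(\Z_p)}(V_x)\,dx.
\end{equation}

\begin{proposition}\label{FL}
For all sufficiently large $p$, the functions $f_{e_K}$ and $f'_{e_K}$ match.
\end{proposition}

\Pf Put $k=\Q_p$, and let $K,K',K^\n$ be the groups of $\Z_p$-points. For large $p$ the cover splits over $K^\n$, compatibly with the $\tilde x_\alpha(\Z_p)$. Write $1_K$ for the genuine function that is supported on $\mu_2K$ and equals $1$ on $K$. Since $\vol K=\vol K'$, we must compare $1_K$ with $1_{K'}$.

\emph{Step 1: reduction to compact $\gamma^\n$.} Let $t\in T'_0(k)$ be the image of $\gamma^\n$, so that $u=\sq(t)$. Suppose that $\val t\notin Y$. Then $SO(\gamma,1_{K'})=0$. Choose $y\in Y'$ with $\langle y,2\val t\rangle$ odd, and a non-square unit $\epsilon$. The element $a=(y,y)(\epsilon)\in K^\n$ has $[a,u]=-1$, so $\gamma_{ax}^\sharp=-a\gamma_x^\sharp a^{-1}$. Hence $O(\gamma,1_K)=0$ as well.

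We may therefore choose $\gamma^\n$ with $\val t=0$. Then $\omega_p(\gamma)=1$, and
\[\gamma_x\in K'\iff\gamma_x^\n\in K^\n,\qquad\sq(\gamma_x)\in K\iff(\gamma_x^\n)^2\in K^\n.\]
Both integrals vanish unless $\gamma^\n$ is compact, which we now assume. Take $\gamma=\gamma_0$ as base point. Then $\sq(\gamma)\in\Sigma(\Z_p)$ has regular reduction, and $1_K(\gamma^\sharp)=1$.

\emph{Step 2: descent.} Let $\gamma^\n=sv$ be the topological Jordan decomposition. Both $s^2$ and $v$ lie in $K^\n$. Let $T^\n\subseteq H\subseteq I$ be the centralizers of $\gamma^\n$, $s$ and $s^2$ in $G^\n$. They are connected, and $I$ is reductive over $\Z_p$. By Lang's theorem $s$ has a stable conjugate in $K^\n$. Its centralizer $H^*$ is reductive over $\Z_p$ and is the quasi-split inner form of $H$.

Geometrically conjugate elements of $K^\n$ of order prime to $p$ are $K^\n$-conjugate \cite[Proposition 7.1]{Ko86}. Hence
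\begin{align*}
O(\gamma,1_K)&=\frac{\vol K^\n}{\vol I(\Z_p)}|D_I(v)|^{1/2}\int_{(I/T^\n)(k)}\varepsilon(x)\,1_{I(\Z_p)}(v_x)\,dx,\\
SO(\gamma,1_{K'})&=\frac{\vol K^\n}{\vol H^*(\Z_p)}|D_{H^*}(v)|^{1/2}\int_{(H^*/T^\n)(k)}1_{H^*(\Z_p)}(v_x)\,dx,
\end{align*}
where $\varepsilon(x)=\tilde s_x^2\tilde s^{-2}$. To obtain this sign, note that the pro-$p$ element $v_x$ commutes with $s_x$ in the cover, and that $\tilde v_x^2$ lies in the splitting of $K^\n$. So $1_K(\gamma_x^\sharp)$ is a constant times $\varepsilon(x)$ on the support. The base point shows that the constant is $1$.

\emph{Step 3: the sign is endoscopic.} Let $I_1$ be the simply-connected cover of the derived group of $I$, and let $T_1\subseteq H_1$ be the preimages of $T^\n\subseteq H$. Define $\kappa(y)=y^*(s)=\pm1$ on the coroot lattice $X_*(T_1)$. This character is Galois invariant. It is trivial on a coroot exactly when that coroot belongs to $H$. Its endoscopic group is therefore the quasi-split form $H_1^*$ of $H_1$, which is unramified.

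Since $H^1(k^{\rm ur},T_1)=1$, we can write $x=gT_1$ with $g\in I_1(k^{\rm ur})$. This group is perfect, so it commutes with the lifts of $s^2$. Lemma \ref{tame} gives $\varepsilon(x)=[\beta,s]$, where $\beta=g^{-1}\sigma(g)\in T_1(k^{\rm ur})$.

The group $H_1$ splits over $k^{\rm ur}$. Let $w:H_1(k^{\rm ur})\to\pi_1(H_1)$ be the Kottwitz homomorphism. The characters $[\,\cdot\,,s]$ and $\kappa\circ w$ are trivial on root subgroups. By \S\ref{covers}(a), both send an element $y(a)$ of a split maximal torus to $\kappa(y)^{\val a}$. So they are equal. The Kottwitz homomorphism is functorial and computes the Tate--Nakayama pairing for $T_1$ \cite[\S7]{Ko97}. Thus $\varepsilon(x)=\langle\inv x,\kappa\rangle$.

\emph{Step 4: conclusion.} Let $V$ be the component of $\log v$ in $\mathfrak i_1$. The reduction of $s^2v^2$ is regular, so that of $V$ is regular nilpotent. Its centralizer in the adjoint group is smooth and connected. By Lang's theorem and Hensel's lemma, $V$ lies on the Kostant section of some $\Z_p$-pinning of $I_1$. Finally,
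\[\vol I(\Z_p)/\vol H^*(\Z_p)=\vol I_1(\Z_p)/\vol H_1^*(\Z_p).\]
The two expressions of Step 2 are therefore equal by (\ref{Ngo}).\EndProof

\section{The Trace Formula on the Cover}\label{trace}

The result of this section is Proposition \ref{geometric}, which writes the trace on $M_\lambda$ as a sum over stable classes of $G'$. Compactness at the real place is essential.

Let $T\subset G_c$ be a maximal $\Q$-torus, and put
\[\KK=H^1(\Q,X^*(T))=(X^*(T)\otimes\Q/\Z)^{\mathrm{Gal}(\bar\Q/\Q)}.\]
Complex conjugation acts on $X^*(T)$ by $-1$. So $\KK$ is killed by $2$, and $|\KK|=|T'(\Q)[2]|$. The group $\KK$ injects into $H^1(\Q_v,X^*(T))$ whenever $T$ is anisotropic at $v$. Call an odd prime \emph{inert} if $T$ is unramified there and Frobenius acts by $-1$. By Chebotarev's theorem there are infinitely many inert primes.

For $\kappa\in\KK$ and $x\in X(\A)$, put $\kappa(x)=\prod_v\langle\inv x_v,\kappa\rangle$. The pre-stabilization of regular elliptic terms \cite{Lan83}, \cite[\S\S6, 9]{Ko86} says that for $F\in C_c^\infty(X(\A))$,
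\begin{equation}\label{pre}
\int_{G_c(\Q)\backslash G_c(\A)}\sum_{x\in X(\Q)}F(g^{-1}x)\,dg=\sum_{\kappa\in\KK}\int_{X(\A)}\kappa(x)F(x)\,dx.
\end{equation}
Let $X_j$ be the twist of $X$ that is homogeneous under $G_j$. For the adjoint groups the formula reads
\begin{equation}\label{pre'}
\int_{G'_j(\Q)\backslash G'_j(\A)}\sum_{x\in X_j(\Q)}F(g^{-1}x)\,dg=|Z|\sum_{\kappa\in\KK'}\int_{X_j(\A)}\kappa(x)F(x)\,dx,
\end{equation}
where $\KK'\subseteq\KK$ is the subgroup of characters that are constant on adelic orbits of the adjoint group.

Let $\mathcal C$ be the set of very regular rational stable classes of $G'$ whose torus is compact over $\R$. Each has local points in $G'_c$ everywhere. The obstruction to a global point lies in the dual of $\KK$, and it can be removed by changing the local point at an inert prime. So every class in $\mathcal C$ meets $G'_c(\Q)$.

Put $f_\infty=\ch_\lambda/\vol G_c(\R)$, extended genuinely. For $z\in Z$, let $\tilde z$ be its rational lift.

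\begin{proposition}\label{geometric}
Let $f=\otimes f_p$ be a genuine test function on $\wt G(\A_f)$, with some $f_p$ supported on regular semisimple elements. Then
\[\tr(f\mid M_\lambda)=\sum_{z\in Z}\ \sum_{\gamma\in\mathcal C}\ \int_{X(\A)}(f_\infty\otimes f)(\tilde z\gamma_x^\sharp)\,dx.\]
\end{proposition}

The quotient is compact, so the trace is a finite sum of contributions from stable classes of regular elements $\delta\in G_c(\Q)$. Let $T$ be the centralizer of $\delta$, and $\bar\delta$ the image of $\delta$ in $T'(\Q)$. The pairs $(z,\gamma)\in Z\times T'(\Q)$ with $z\sq(\gamma)=\delta$ correspond to the square roots of $\bar\delta$ in $T'(\Q)$. The proposition therefore follows from the next two lemmas.

\begin{lemma}
If $\bar\delta$ is a square in $T'(\Q)$, the stable class of $\delta$ contributes the sum of the above integrals over the pairs $(z,\gamma)$ with $z\sq(\gamma)=\delta$.
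\end{lemma}

\Pf Fix one pair $(z,\gamma)$. For $x\in X(\Q)$, the element $\tilde z\gamma_x^\sharp$ is the rational lift of $\delta_x$. So the contribution is (\ref{pre}) with $F(x)=(f_\infty\otimes f)(\tilde z\gamma_x^\sharp)$.

The other pairs are $(z_t,\gamma t)$ with $t\in T'(\Q)[2]$. The construction of $\Lambda$ works Zariski-locally on $X$. Hence the ratio of $\tilde z_t(\gamma t)_x^\sharp$ to $\tilde z\gamma_x^\sharp$ is a section of $K_2/2$ on $X$, and it gives a class in $\Br X$.

Over $\bar\Q$, the variety $X$ is an affine bundle over the flag variety. Its Brauer group is therefore trivial, its units are constant, and its Picard group is $X^*(T)$. So every class in $\Br X$ is a constant plus the cup product of some element of $\KK$ with the torsor $G_c\to X$ \cite[Theorem 4.1.1]{Sk01}. By reciprocity, our ratio equals $\kappa_t(x)$ on $X(\A)$ for some $\kappa_t\in\KK$.

Corollary \ref{kappa} at an inert prime shows that $t\mapsto\kappa_t$ is injective. It is bijective because the two sets have the same size. Thus the terms of (\ref{pre}) are exactly the integrals attached to the pairs.\EndProof

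\begin{lemma}
If $\bar\delta$ is not a square in $T'(\Q)$, the stable class of $\delta$ contributes zero.
\end{lemma}

\Pf Let $a\neq0$ be the Kummer class of $\bar\delta$ in $H^1(\Q,T'[2])=H^1(\Q,X^*(T)/2)$. Let $b\in H^2(\Q,X^*(T))$ be its Bockstein. We claim that $b\ne0$. Otherwise $a$ is the image of some $\kappa\in\KK$. Since $T'(\R)$ is divisible, $a_\infty=0$. So $\kappa_\infty\in2H^1(\R,X^*(T))=0$. This forces $\kappa=0$, a contradiction.

The commutator defines a class $C\in\Br(T\times T)$. It equals the cup product of the Kummer class of the first variable in $T$ with that of the image of the second variable in $T'$. Indeed, the two classes agree over $\bar\Q$ by \S\ref{covers}(a), and both vanish on $T\times1$ and $1\times T$. Their difference thus lies in the normalized algebraic Brauer group $H^2(\Q,X^*(T))^{\oplus2}$ and has zero components. It follows that $C(t,\delta)=t\cup b$.

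Suppose that $b_p\neq0$ for some prime $p$. By local duality, some element of $T(\Q_p)$ conjugates $\tilde\delta$ to $-\tilde\delta$. The same holds for every rational stable conjugate of $\delta$. So all the orbital integrals vanish.

Otherwise $b$ is trivial at all places, since $b_\infty=0$. By Poitou--Tate duality there is a locally trivial $\zeta\in H^1(\Q,T)$ that pairs with $b$ to give $-1$. By the Hasse principle for $G_c$, twisting by $\zeta$ permutes the rational classes in the stable class. Let $\delta_2$ be the twist of $\delta_1$. The variety $P=\{g:g\delta_1g^{-1}=\delta_2\}$ is a $T$-torsor of class $\pm\zeta$. The section $g\tilde\delta_1g^{-1}\tilde\delta_2^{-1}$ of $K_2/2$ defines a class $\mathcal A\in\Br P$, which satisfies
\[\mathcal A(gt)=\mathcal A(g)+C(t,\delta).\]
So $\mathcal A$ is algebraic, and it corresponds to $b$ under the canonical map to $H^2(\Q,X^*(T))$ \cite[\S6]{San81}. The Brauer--Manin pairing on $P$ is the Poitou--Tate pairing, up to sign (\cite[\S8]{San81}; see also \cite{D24}). Therefore $g\tilde\delta_1g^{-1}=-\tilde\delta_2$ in the adelic cover for $g\in P(\A)$. The terms of $\delta_1$ and $\delta_2$ are opposite, and the total contribution equals its own negative.\EndProof

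Put $f'_\infty=\ch_{2\lambda+\rho}/\vol G'_c(\R)$. Both $T(\R)$ and $T'(\R)$ have volume $(2\pi)^r$, and $|D(\sq\gamma)|^{1/2}=|D(\gamma)|^{1/2}|\ch_\rho(\gamma)|$. So Lemma \ref{real} and (\ref{Weyl}) give
\begin{equation}\label{arch}
O(\gamma,f_\infty)=(2\pi)^{-r}|D(\gamma)|^{1/2}\ch_{2\lambda+\rho}(\gamma)=SO(\gamma,f'_\infty).
\end{equation}
By the product formulas for $D$, $\omega$ and $d$, the term $(1,\gamma)$ of Proposition \ref{geometric} is therefore
\begin{equation}\label{term}
d\cdot SO(\gamma,f'_\infty)\prod_p|d|_p\,\omega_p(\gamma)\,O(\gamma,f_p).
\end{equation}

\section{Matching in the Hecke Algebra}\label{matching}

We can now prove the local theorem. The argument does not distinguish $p=2$ from the other primes.

\begin{theorem}\label{local}
For every prime $p$ and every $h\in\HH_p$, the functions $f_h$ and $f'_h$ match.
\end{theorem}

\Pf Both sides of (\ref{match}) are locally constant. By weak approximation, it suffices to prove the identity at a very regular $\gamma\in G'_c(\Q)$. Take $\lambda=0$ and an inert prime $q\neq p$. At each prime $v\neq p$ we choose matching functions $f_v,f_v'$ with $SO(\gamma,f'_v)\neq0$.

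At almost all $v$ we use $e_K$, by Proposition \ref{FL}. At the remaining $v\ne p,q$, let $f_v$ be supported near the fiber over $\sq(\gamma)$, with $O(\gamma,f_v)\neq0$. The left side of (\ref{match}) is then locally constant and compactly supported on the space of very regular stable classes. So it is the stable orbital integral of some $f'_v$.

At $q$, choose $\varphi\in C_c^\infty(X(\Q_q))$ with integral $1$ over each $G(\Q_q)$-orbit. Let $\mathcal U$ be a small compact open neighborhood of $\gamma$ in $T'(\Q_q)$. The maps $(x,\eta)\mapsto\eta_x$ and $(x,\eta)\mapsto\sq(\eta_x)$ are open embeddings of $X(\Q_q)\times\mathcal U$. Define a genuine function and a linear function by
\[f_q(\eta_x^\sharp)=\varphi(x),\qquad f'_q(\eta_x)=c_0\,\varphi(x),\]
and by zero elsewhere. If $z\sq(\eta t)=\sq(\eta)$ with $t\neq1$, then $\int f_q(\tilde z(\eta t)_x^\sharp)\,dx=0$ by Corollary \ref{kappa}. So $f_q$ and $f_q'$ match for a suitable constant $c_0\neq0$, and the terms with $z\ne1$ in Proposition \ref{geometric} vanish. The choice of $\varphi$ also kills the terms with $\kappa\neq1$ in (\ref{pre'}).

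For $h\in\HH_p$ put
\[R(h)=d^{-1}\tr(f_h\otimes f^p\mid M_0)-|Z|^{-1}\tr(f'_h\otimes f'^p\mid S_{c,0}).\]
This is a finite combination of characters of simple $\HH_p$-modules. By (\ref{term}) and (\ref{pre'}),
\[R(h)=\sum_{\eta\in\mathcal C}\Big(|d|_p\,\omega_p(\eta)O(\eta,f_h)-SO(\eta,f'_h)\Big)\prod_{v\neq p}SO(\eta,f'_v).\]
Proposition \ref{elementary} gives $R(\theta_\mu)=0$ for strictly dominant $\mu$. So $R=0$ by Lemma \ref{separate}, for every small $\mathcal U$.

Now fix $h$. Only finitely many classes $\eta$ can contribute, since they are rational points of $T'_0/W$ in a compact adelic set. Shrink $\mathcal U$ until $\gamma$ is the only one. Its product over $v\ne p$ is nonzero, since $\ch_\rho(\gamma)\neq0$. This proves (\ref{match}) at $\gamma$.\EndProof

\section{Global Shimura Correspondence}\label{global}

Fix $\lambda$. Let $h=\otimes h_p$, with $h_p=e_K$ for almost all $p$. Call $h$ \emph{regular} if some $h_p$ is $\theta_\mu$ with $\mu$ strictly dominant. For regular $h$, define the stable trace
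\[ST(h)=|Z|\sum_{\gamma\in\mathcal C}SO(\gamma,f'_\infty)\prod_pSO(\gamma,f'_{h_p}).\]
We show that both sides of Theorem \ref{A} are computed by $ST$.

Under translation by $\tilde z$, the function $f_\infty\otimes f_h$ transforms by a character of $Z$ that does not depend on $h$. Replacing $\xi$ by $\xi+\nu$ multiplies the central character of $\tau$ at $2$ by $(-1,\nu(z))_2=\nu(z)$, and it leaves the types at odd primes unchanged. So exactly one $\xi$ makes the character trivial, and we fix this choice. For the other choices $M_\lambda$ has no vectors of the given type. Proposition \ref{geometric}, (\ref{term}) and Theorem \ref{local} now give the following.

\begin{theorem}\label{stable}
For regular $h$ we have $\tr(f_h\mid M_\lambda)=d\cdot ST(h)$.
\end{theorem}

On the linear side we use Arthur's formula \cite[Theorem 6.1, Corollary 6.2]{A89}, which applies because $2\lambda+\rho$ is a regular weight. It states that
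\begin{equation}\label{Arthur}
\tr(f'\mid S_{j,\lambda})=(-1)^{q_j}\sum_M(-1)^{\dim A_M}\frac{|W_0^M|}{|W_0|}\sum_\gamma\frac{\chi(M_\gamma)}{|\iota^M(\gamma)|}\,\Phi_M(\gamma)\,f'_M(\gamma).
\end{equation}
Here $M$ runs over the semistandard rational Levi subgroups of $G'_j$, with split center $A_M$, and $\gamma$ runs over the $\R$-elliptic classes in $M(\Q)$. The coefficient $\chi(M_\gamma)/|\iota^M(\gamma)|$ depends only on the centralizer of $\gamma$ in $M$. The term $f'_M(\gamma)$ is the orbital integral of the constant term of $f'$. The function $\Phi_M$ is $(-1)^{q_j}|D^G_M|^{1/2}$ times the sum of the characters of the $\Pi_\infty$.

The integer $q_j$ is half the dimension of the symmetric space, and it is even. For $E_8$ it is $0$, $56$ or $64$. In type $D$ the groups $G_j(\R)$ are $\mathrm{Spin}(a,b)$ with $a$ and $b$ divisible by $4$.

\begin{lemma}\label{Levi}
If $M\neq G'_j$ and $\gamma\in M(\R)$ lies in a maximal torus that is compact modulo $A_M$, then $\sum_{t\in A_M[2]}\Phi_M(\gamma t)=0$.
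\end{lemma}

\Pf By continuity we may assume that all the $\gamma t$ are regular. On such tori, Goresky--Kottwitz--MacPherson \cite[\S5]{GKM97} express the stable discrete series character as an alternating sum of parabolically induced characters. The inducing data are constituents $F$ of $H^*(\mathfrak n_P,V_{2\lambda+\rho})$, twisted by positive characters. (Passing to duals only replaces $P$ by its opposite.) Thus $\Phi_M(\gamma)$ is a combination of the functions $|D^L_M(\gamma)|^{1/2}\tr F(\gamma)$, for $P=LN$ with $L\supseteq M$. The coefficients do not change under $\gamma\mapsto\gamma t$.

Choose positive roots so that $P$ and $M$ are standard and $|\alpha(\gamma)|\geq1$ for the positive roots of $L$. The same choice works for $\gamma t$. Up to a positive factor unchanged by $t$, the quantity $|D_M^L(\gamma)|^{1/2}$ is $\prod(1-\alpha(\gamma)^{-1})$, taken over the positive roots of $L$ outside $M$.

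By the formulas of Kostant and Weyl, this product times $\tr F$ is a signed sum of characters of $M$ with highest weights $2w(\lambda+\rho)-\rho$. All these weights are congruent to $2\lambda+\rho$ modulo $2Y$. It therefore suffices to show that $2\lambda+\rho=\sum c_i\alpha_i$ is nontrivial on $A_M[2]$. Equivalently, we need an odd $c_i$ with $\alpha_i$ outside $M$.

Since $M$ is an inner form of a split group and has an $\R$-elliptic torus, its Weyl group acts by $-1$ on its roots through some element. So its components have type $A_1$, $D_{2m}$ or $E_7$.

For $E_8$, the coefficients of $\alpha_7$ and $\alpha_8$ in $\rho$ are $57$ and $29$. No such proper $M$ contains both roots.

For $D_r$, every $\langle2\lambda+\rho,\alpha_i\rangle$ is odd. Taking $i=1$ shows that $c_2$ is odd. Taking $i=2$ shows that some neighbor of $\alpha_2$ has an odd coefficient. The only subdiagram of type $D_{2m}$, $m\ge2$, containing $\alpha_2$ is the whole diagram. So again $M$ omits one of these roots.\EndProof

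\begin{proposition}\label{linear}
For regular $h$ we have $\sum_jn_j\tr(f'_h\mid S_{j,\lambda})=2^r\,ST(h)$.
\end{proposition}

\Pf At each prime, the constant term of $f'_h$ has nonzero trace only on Iwahori-spherical representations of $M$, and $A_M[2]$ acts trivially on these. By Kazhdan's density theorem, $(f'_h)_M(\gamma t)=(f'_h)_M(\gamma)$ for $t\in A_M[2]$. So the terms with $M\neq G'_j$ in (\ref{Arthur}) cancel by Lemma \ref{Levi}.

In the remaining term only very regular $\gamma$ occur. Each contributes
\[\vol(T'(\Q)\backslash T'(\A))\cdot(2\pi)^{-r}\ch_{2\lambda+\rho}(\gamma)\]
times its finite orbital integral. A $G'_j(\R)$-orbit in $X_j(\R)$ is a union of $n_j$ orbits of $G_j(\R)$. So we may apply (\ref{pre'}) with a real factor whose integral over each $G_j(\R)$-orbit is $n_j^{-1}(2\pi)^{-r}\ch_{2\lambda+\rho}(\gamma)$.

As $j$ varies, these orbits are indexed by $H^1(\R,T)$, which has order $2^r$. The integrals at the primes do not depend on $j$. After multiplying by $n_j$ and summing over $j$, the $\kappa$-term acquires the factor $\sum_{x\in H^1(\R,T)}\langle x,\kappa\rangle$. This is $2^r$ if $\kappa=1$. It is $0$ otherwise, because $\KK$ injects into $H^1(\R,X^*(T))$.\EndProof

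\begin{theorem}\label{main}
Let $\pi$ and $\Pi$ be as in Theorem \ref{A}.
\begin{enumerate}
\item We have $d|Z|\,\wt m(\pi)=\sum_jn_jm_j(\Pi)$.
\item If some $\Pi_\ell$ is an unramified twist of the Steinberg representation, then $\wt m(\pi)=d\,m_c(\Pi)$.
\end{enumerate}
\end{theorem}

\Pf Since $2^r=d^2|Z|$, Theorem \ref{stable} and Proposition \ref{linear} give
\[d|Z|\tr(f_h\mid M_\lambda)=\sum_jn_j\tr(f'_h\mid S_{j,\lambda})\]
for regular $h$. Choose $N$ so that $\pi$ is spherical outside $2N$. At this level both sides are characters of finite-dimensional semisimple modules. The algebra acting is the tensor product of the $\HH_p$ for $p\mid2N$ and the spherical algebras at the other primes.

Take $h_2=\theta_\mu$ with $\mu$ strictly dominant, and let the other components vary. Linear independence of characters separates the simple modules away from $2$. Lemma \ref{separate} then separates those at $2$. This proves (1), and also the first isomorphism of Corollary \ref{B}. Applying the spherical idempotent of $\HH_2$ gives the second.

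For (2), write $\Pi_\ell=\nu\otimes\mathrm{St}$. Let $f'_{h_\ell}$ be $\nu^{-1}$ times Kottwitz's Euler--Poincar\'e function, which can be taken Iwahori-biinvariant. We use two of its properties \cite[\S2]{Ko88}.

First, its regular orbital integrals vanish off the elliptic set and are constant on stable classes. So the terms with $\kappa\neq1$ in (\ref{pre'}) vanish. If $h_p=\theta_\mu$ with $\mu$ strictly dominant at some $p\neq\ell$, we get $\tr(f'_h\mid S_{c,\lambda})=ST(h)$. By Proposition \ref{linear},
\[\sum_jn_j\tr(f'_h\mid S_{j,\lambda})=2^r\tr(f'_h\mid S_{c,\lambda}).\]

Second, since $r$ is even, its trace is $1$ on $\nu$ and on $\nu\otimes\mathrm{St}$, and it is $0$ on all other irreducible unitary representations. An automorphic representation with a one-dimensional component at $\ell$ is one-dimensional, by strong approximation. It cannot occur in $S_{j,\lambda}$, because $2\lambda+\rho\neq0$. Separating characters as before gives $\sum_jn_jm_j(\Pi)=2^rm_c(\Pi)$. Now (2) follows from (1).\EndProof

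\noindent\textbf{Remark:} The hypotheses on $G$ are used through the existence of the definite pure inner form $G_c$, even in the proof of Theorem \ref{local}. We have not treated the other simply-laced types, levels deeper than Iwahori, or genuine forms on the non-compact real forms.

\end{document}
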